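\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Classification of blow-up rates for the corotational\\
harmonic map heat flow in dimensions $d\ge 7$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $d\ge 7$ and $\Omega:=\{x\in{\bf R}^d:|x|<L\}$, where $0<L\le\infty$.
Consider the harmonic map heat flow
$$
\partial_t\Phi=\Delta\Phi+|\nabla\Phi|^2\Phi,
\qquad \Phi(\cdot,t):\Omega\to{\bf S}^d\subset{\bf R}^{d+1},
$$
with fixed boundary values if $L<\infty$.
A map is called corotational if it has the form
$$
\Phi=\Phi_u:=\Big(\frac{x}{r}\sin u(r,t),\,\cos u(r,t)\Big),\qquad r=|x|.
$$
For such maps $|\nabla\Phi|^2=u_r^2+(d-1)r^{-2}\sin^2u$, and the flow becomes
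\begin{equation}
\label{eq:1.1}
\left\{
\begin{array}{l}
\displaystyle u_t=u_{rr}+\frac{d-1}{r}u_r-\frac{d-1}{2r^2}\sin 2u,\qquad 0<r<L,\quad t>0,\vspace{5pt}\\
u(0,t)=0,\qquad u(r,0)=u_0(r),\qquad u(L,t)=u_0(L)\ \mbox{ if }L<\infty.
\end{array}
\right.
\end{equation}
Let $T$ be the supremum of the times up to which the solution exists with bounded $\nabla\Phi$.
We work under the following condition:
$$
(A)\qquad
\left\{
\begin{array}{ll}
({\rm i}) & \mbox{$u_0$ is bounded and $u_0(0)=0$};\vspace{3pt}\\
({\rm ii}) & \mbox{$\Phi_{u_0}$ is smooth on $\overline{\Omega}$ and has a bounded gradient};\vspace{3pt}\\
({\rm iii}) & T<\infty.
\end{array}
\right.
$$
Then $\|\nabla\Phi(t)\|_\infty$ is unbounded as $t\to T$,
while the limit $u(r,T)$ exists for every $r>0$.
Finite time blow-up in dimensions $d\ge3$ has been known since the work of Coron and Ghidaglia~\cite{CG}
and of Chen and Ding~\cite{CD}.
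The purpose of this paper is to determine all the rates at which solutions of \eqref{eq:1.1} can blow up.
\vspace{5pt}

The following notation is used throughout.
We write $f\preceq g$ if $f\le Cg$ with a constant $C$ independent of the variables under consideration,
$f\asymp g$ if $f\preceq g\preceq f$, and $f\sim g$ if $f/g\to1$.
Put $(a)_j:=a(a+1)\cdots(a+j-1)$ and
\begin{equation}
\label{eq:1.2}
K:=d-1,\qquad \gamma:=\frac{d-2-\sqrt{d^2-8d+8}}{2},\qquad n:=d-2\gamma.
\end{equation}
Thus $\gamma=2$ and $n=3$ if $d=7$, while $1<\gamma<2$ and $n>3$ if $d\ge8$.
The constant $\pi/2$ solves the differential equation in \eqref{eq:1.1} and represents the singular equator map.
The linearization at $\pi/2$ is the Schr\"odinger operator
$$
H:=-\Delta-K|x|^{-2},
$$
which is nonnegative and has the positive harmonic function $U(r):=r^{-\gamma}$.
Let $Q$ be the stationary solution on $(0,\infty)$ with $Q(0)=0$ and $Q'(0)=1$.
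It satisfies
\begin{equation}
\label{eq:1.3}
Q'>0,\qquad q(r):=\frac{\pi}{2}-Q(r)\sim a_0r^{-\gamma}\quad\mbox{as}\quad r\to\infty,
\end{equation}
for some $a_0>0$ (see \cite{JK} and \cite[Section~2]{GIN}). For $d=7$ we also put
\begin{equation}
\label{eq:1.4}
I_0:=\int_0^\infty(6q-3\sin 2q)\,r^2dr\in(0,\infty),\qquad
\kappa:=\frac{3I_0}{8\sqrt{\pi}\,a_0}.
\end{equation}

For $3\le d\le 6$ there are self-similar blow-up solutions (Fan~\cite{F}).
For $d\ge7$ the earlier results are as follows.
\vspace{3pt}
\newline
(a) Bizo\'n and Wasserman~\cite{BW} proved that there are no nontrivial smooth self-similar blow-up solutions.
Hence blow-up is of type~II, that is, $(T-t)^{1/2}\|\nabla\Phi(t)\|_\infty$ is unbounded.
\vspace{3pt}
\newline
(b) Using matched asymptotics, Biernat~\cite{B} predicted the rates $(T-t)^{-\ell/\gamma}$, $\ell=1,2,\dots$,
with a logarithmic correction for $(d,\ell)=(7,1)$.
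On formal and numerical grounds he identified $\ell=1$ as the generic case.
\vspace{3pt}
\newline
(c) Solutions with these rates were constructed for $2\ell>\gamma$ by Biernat and Seki~\cite{BS1}
and by Ghoul, Ibrahim and Nguyen~\cite{GIN}, who also proved stability of codimension $\ell-1$.
The logarithmic case was constructed in \cite{BS2}.
\vspace{5pt}

The results in (c) concern specially prepared initial data.
They leave open whether other rates occur, and which rate a given solution selects.
Classification theorems are available for some other equations.
Matano~\cite{Ma} and Mizoguchi~\cite{Mi1,Mi2} determined, under additional hypotheses,
the radial type~II rates of $u_t=\Delta u+u^p$ above the Joseph--Lundgren exponent.
For the energy-critical equivariant flow from ${\bf R}^2$ to ${\bf S}^2$, see \cite{KM}, \cite{JeK} and \cite{Ki}.
We know of no classification for \eqref{eq:1.1}.

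The main result shows that the list in (b) is complete.
It assumes no smallness, monotonicity, finiteness of the energy, or restriction on the number of sign changes.
\begin{theorem}
\label{Theorem:1.1}
Let $d\ge7$ and assume condition~$(A)$.
After replacing $u$ by $-u$ if necessary, there exist an integer $\ell\ge1$ and a positive function $\lambda(t)$ such that
\begin{gather}
\label{eq:1.5}
\sup_{0<r<L}\Big|u(r,t)-Q\Big(\frac{r}{\lambda(t)}\Big)-\Big(u(r,T)-\frac{\pi}{2}\Big)\Big|\to0,\\
\label{eq:1.6}
u_r(0,t)\sim\frac{1}{\lambda(t)},\qquad
\|\nabla\Phi(t)\|_\infty\sim\frac{\|\nabla\Phi_Q\|_{L^\infty({\bf R}^d)}}{\lambda(t)},
\end{gather}
as $t\to T$. Furthermore, the following holds as $t\to T$ and $r\to0$.
\begin{itemize}
\item[{\rm(I)}] If $(d,\ell)\ne(7,1)$, then, for some $c>0$,
$$
\lambda(t)\sim c\,(T-t)^{\ell/\gamma},\qquad
u(r,T)-\frac{\pi}{2}\sim\frac{(-1)^{\ell+1}a_0c^\gamma}{4^\ell(n/2)_\ell}\,r^{2\ell-\gamma}.
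$$
\item[{\rm(II)}] If $(d,\ell)=(7,1)$, then
$$
\lambda(t)\sim\frac{\sqrt{T-t}}{\kappa\,|\log(T-t)|},\qquad
u(r,T)-\frac{\pi}{2}\sim\frac{a_0}{24\kappa^2(\log r)^2}.
$$
\item[{\rm(III)}] For small $r_0>0$ and $t$ close to $T$,
the function $u(\cdot,t)-\pi/2$ has exactly $\ell$ zeros in $(0,r_0)$, and they are simple.
\end{itemize}
\end{theorem}
We call $\ell$ the index of the blow-up. The constants in (II) do not depend on the initial data.
Table~1 lists the resulting rates, all of which occur by (c).
\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|c||c|c|}
\hline
 & $\ell=1$ & $\ell\ge2$\\
\hline\hline
$d=7$ & $(T-t)^{-1/2}|\log(T-t)|$ & $(T-t)^{-\ell/2}$\\
\hline
$d\ge8$ & $(T-t)^{-1/\gamma}$ & $(T-t)^{-\ell/\gamma}$\\
\hline
\end{tabular}
\caption{Blow-up rates of $\|\nabla\Phi(t)\|_\infty$}
\end{table}

The number of sign changes of $u(\cdot,t)-\pi/2$ does not increase in time, so (III) yields:
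\begin{corollary}
\label{Corollary:1.1}
Assume condition~$(A)$ and $u_0\ge0$.
Then $\ell$ is at most the number of sign changes of $u_0-\pi/2$.
In particular, $\ell=1$ if $u_0$ is nondecreasing.
\end{corollary}
The second theorem proves that $\ell=1$ is generic.
\begin{theorem}
\label{Theorem:1.2}
Let $d\ge 7$, let $u_0$ satisfy $(A)$~{\rm(i), (ii)}, and let $\zeta\in C_0^\infty((0,L))$ with $\zeta\ge0$ and $\zeta\not\equiv0$.
For $j\ge2$, let $\Sigma_j$ be the set of $\sigma\in{\bf R}$ such that the solution with initial data $u_0+\sigma\zeta$
blows up in finite time with index at least $j$.
Then the Hausdorff dimension of $\Sigma_j$ is at most $1/j$.
In particular, for almost every $\sigma$ the solution either is global or blows up with $\ell=1$.
\end{theorem}

The proofs start from an idea of Ioku, Ishige and Yanagida~\cite{IIY}.
For a nonnegative Schr\"odinger operator with inverse square decay,
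they bound solutions of the heat equation inside a parabolic cone
by a function of time multiplied by the harmonic function $U$.
That function of time is read off from local $L^\infty$ estimates at the edge of the cone,
and the barriers are built from $U$ and a solution $F$ of $-HF=U$.
We use this principle in the backward cone $r\preceq\sqrt{T-t}$.
It applies to the nonlinear problem because $u_t$ and the difference of any two solutions
satisfy linear equations whose potentials are dominated by that of $H$.
Applied to $u_t$, it shows that exactly one bubble forms.
Applied to $u-\pi/2$, it makes the nonlinear term a higher order perturbation,
and the pair $U$, $F$ then relates $\lambda(t)$ to the first Taylor coefficient of $(u-\pi/2)/U$ at $(0,T)$.

This argument does not exclude that $(u-\pi/2)/U$ vanishes to infinite order.
To do so we apply the Harnack inequality to a determinant of solutions of the type
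introduced by Karlin and McGregor~\cite{KMc}.
In contrast to the braid group method of \cite{Ma,Mi2}, no special blow-up solutions are needed for comparison.
The dichotomy used for $d=7$ is in the spirit of Merle and Zaag~\cite{MZ},
and the proof of Theorem~\ref{Theorem:1.2} follows the approach to generic regularity
through monotone families in \cite{FRS}.
\vspace{3pt}

Section~2 collects estimates related to $H$.
Section~3 describes $u$ in the parabolic cone.
Sections~4 and 5 give a lower estimate and the asymptotic expansion of $u-\pi/2$, respectively.
The two theorems are proved in Sections~6 and 7.

\section{Preliminaries}
Until the end of Section~6 we assume condition~$(A)$. We write $\tau:=T-t$ and
$$
D_R:=\{(r,t):0<r<R,\ T-R^2<t<T\},
$$
and fix $R_0>0$ with $8R_0<\min\{L,\sqrt T\}$.

Comparison with multiples of $\pi$ shows that $u$ is bounded.
By parabolic regularity, $u$ extends smoothly to $t=T$ for $r>0$,
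and $u_r$, $u_t$ are bounded on $\{r\ge R,\ t\ge T/2\}$ for each $R>0$.
Interior estimates at the scale $r$ give
\begin{equation}
\label{eq:2.1}
r|u_r|+r^2|u_t|\preceq1\quad\mbox{in}\quad D_{4R_0},
\end{equation}
together with the analogous bounds for higher derivatives.

Let $v$ be $u_t$ or the difference of two solutions of the differential equation in \eqref{eq:1.1}.
Then $v_t=\Delta v+Vv$ with $|V|\le Kr^{-2}$. Since $HU=0$, the function $w:=v/U$ satisfies
\begin{equation}
\label{eq:2.2}
w_t=\Delta_nw-Ww,\qquad
\Delta_n:=\partial_r^2+\frac{n-1}{r}\partial_r,\qquad 0\le W\le 2Kr^{-2}.
\end{equation}
If $v$ is bounded, then $w\to0$ as $r\to0$.
Hence the comparison principle holds for bounded solutions without any condition at $r=0$.
For $v=u$ and $v=\pi/2-u$, the coefficient $r^2V$ is a smooth function of $u$, and interior estimates give
\begin{equation}
\label{eq:2.3}
r|v_r(r,t)|+r^2|v_t(r,t)|\preceq\sup_{(r/2,2r)\times(t-r^2,t)}|v|,\qquad (r,t)\in D_{2R_0}.
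\end{equation}

Put $d\nu:=r^{n-1}dr$. The heat kernel of $\Delta_n$ with respect to $\nu$ is the Bessel kernel
$$
E(r,\xi,t):=\frac{2^{1-n}}{\Gamma(n/2)}\,t^{-n/2}e^{-(r^2+\xi^2)/4t}
\sum_{i=0}^\infty\frac{(r\xi/4t)^{2i}}{i!\,(n/2)_i},\qquad t>0,
$$
which we extend by zero to $t\le0$.
It is symmetric in $(r,\xi)$, has $\nu$-integral $1$, and is parabolically homogeneous of degree $-n$.
It is a smooth function of $(r^2,\xi^2,t)$ outside $\{r=\xi,\ t=0\}$. We write
$$
G(\xi,t):=E(0,\xi,t),\qquad
\langle w\rangle_R:=R^{-n-2}\iint_{D_R}|w|\,d\nu\,dt.
$$
Let $w_t=\Delta_nw-N$ in $D_R$, with $w$ bounded for $t\le t'$ whenever $t'<T$.
Let $\eta$ be a smooth cut-off function that equals $1$ near $(0,T)$ and vanishes near $r=R$ and near $t=T-R^2$.
Duhamel's formula and an integration by parts give
\begin{equation}
\label{eq:2.4}
(\eta w)(r,t)=\iint\big\{w\,(\eta_sE+E\Delta_n\eta+2\eta_\xi E_\xi)-\eta NE\big\}\,d\nu(\xi)\,ds,
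\end{equation}
where $E=E(r,\xi,t-s)$.
The origin does not contribute, since removing $\{\xi<\delta\}$ by a further cut-off produces an error $O(\delta^{n-2})$.

The first proposition says that, near the vertex of the cone,
$|v|$ is bounded by $U$ times an average of $v/U$.
\begin{proposition}
\label{Proposition:2.1}
Let $w$ solve \eqref{eq:2.2} in $D_{2R}$ and be bounded for $t\le t'$ whenever $t'<T$.
Then, for $(r,t)\in D_R$,
$$
|w(r,t)|+\iint_{D_R}E(r,\xi,t-s)\,W|w|\,d\nu(\xi)\,ds\le C\langle w\rangle_{2R},
$$
where $C$ depends only on $d$.
\end{proposition}
{\bf Proof.}
By Kato's inequality, $|w|_t\le\Delta_n|w|-W|w|$.
Hence \eqref{eq:2.4} holds for $|w|$ with $N=W|w|$ and with $\le$ in place of the equality.
Take $\eta=1$ on $D_{3R/2}$. By the homogeneity and smoothness of $E$,
the factor multiplying $|w|$ is then $O(R^{-n-2})$, and the inequality follows.
$\Box$
\vspace{5pt}

The second proposition uses $U$ and $F=r^{2-\gamma}/2n$ as a barrier.
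\begin{proposition}
\label{Proposition:2.2}
Let $z$ be a bounded $C^2$ function on $(0,R]$ such that
$$
\Big|\Delta z+\frac{K}{2r^2}\sin 2z\Big|\le MU,\qquad z(R)=\iota q(R/\mu),
$$
where $M\ge0$, $\mu>0$ and $\iota\in\{\pm1\}$. Then
$$
|z(r)-\iota q(r/\mu)|\le\frac{MR^2}{2n}\,U(r),\qquad 0<r\le R.
$$
\end{proposition}
{\bf Proof.}
The function $v:=|z-\iota q(\cdot/\mu)|$ satisfies $Hv\le MU$ in the sense of distributions.
Thus $w:=v/U$ satisfies $-\Delta_nw\le M$ and vanishes at $r=0$ and $r=R$.
The maximum principle gives $w\le M(R^2-r^2)/2n$.
$\Box$

\section{Behavior of $u$ in the parabolic cone}
Define
\begin{equation}
\label{eq:3.1}
\lambda(t):=\inf\{r\in(0,L):|u(r,t)|=Q(1)\}\in(0,\infty].
\end{equation}
The aim of this section is the following.
\begin{proposition}
\label{Proposition:3.1}
We have $\lambda(t)=o(\sqrt\tau)$ as $t\to T$. After replacing $u$ by $-u$ if necessary,
\begin{equation}
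\label{eq:3.2}
\lim_{R\to0}\,\sup_{(r,t)\in D_R}|u(r,t)-Q(r/\lambda(t))|=0.
\end{equation}
\end{proposition}
We begin by showing that $u$ is almost stationary at all small scales.
\begin{lemma}
\label{Lemma:3.1}
We have $|u_t|\preceq U$ in $D_{R_0}$, and $\sup_{D_R}r^2|u_t|\to0$ as $R\to0$.
\end{lemma}
{\bf Proof.}
The function $w:=u_t/U$ satisfies \eqref{eq:2.2} with $W=2Kr^{-2}\cos^2u$,
and $\langle w\rangle_{2R_0}<\infty$ by \eqref{eq:2.1}.
Proposition~\ref{Proposition:2.1} gives the first assertion.
If $d\ge8$, this implies the second one, because $\gamma<2$.

Let $d=7$, so that $w=r^2u_t$.
Letting $(r,t)\to(0,T)$ in Proposition~\ref{Proposition:2.1} and using Fatou's lemma, we obtain
\begin{equation}
\label{eq:3.3}
\iint_{D_{R_0}}G(r,T-t)\,|u_t|\cos^2u\,d\nu\,dt<\infty.
\end{equation}
Let $R_k\to0$. By \eqref{eq:2.1} and its higher order versions, a subsequence of $u(R_kr,T+R_k^2t)$
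converges smoothly on compact subsets of $(0,\infty)\times(-\infty,0)$ to a function $\tilde u$.
The integral in \eqref{eq:3.3} is invariant under this scaling, and its part over $D_R$ tends to $0$ as $R\to0$.
Hence $\tilde u_t\cos^2\tilde u=0$, that is, $2\tilde u+\sin2\tilde u$ is independent of $t$.
Since $y\mapsto2y+\sin2y$ is injective, $\tilde u_t=0$.
As $w$ is bounded, dominated convergence yields $\langle w\rangle_{2R}\to0$ as $R\to0$.
Proposition~\ref{Proposition:2.1} now gives $\sup_{D_R}|w|\to0$.
$\Box$
\vspace{5pt}

The next lemma treats the equation at a fixed time in the variable $\rho=\log r$.
We interpret $Q(r/\infty)$ as $0$.
\begin{lemma}
\label{Lemma:3.2}
For every $\delta>0$ there exists $\epsilon>0$ with the following property. If
$$
\theta''+(d-2)\theta'-\frac K2\sin2\theta=g,\qquad|g|\le\epsilon\quad\mbox{on}\quad(-\infty,\rho_0],
$$
and $(\theta,\theta')\to(0,0)$ as $\rho\to-\infty$, then
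$|\theta(\rho)-\iota Q(e^\rho/\mu)|\le\delta$ on $(-\infty,\rho_0]$
for some $\iota\in\{\pm1\}$ and $\mu\in(0,\infty]$.
\end{lemma}
{\bf Proof.}
Extending $g$ by zero, we may assume that the equation holds on ${\bf R}$.
For $g=0$, the point $(0,0)$ is a hyperbolic saddle with unstable orbits $\pm Q(e^\rho/\mu)$,
and the points $(\pm\pi/2,0)$ are exponentially stable.
Take a small closed disk $\mathcal B$ centered at $(0,0)$ such that orbits staying in $\mathcal B$ for $\rho\le0$
lie on the unstable manifold, and only the saddle stays in $\mathcal B$ for all $\rho$.

Consider solutions $\theta_k$ with $\sup|g_k|\to0$.
It suffices to prove the assertion along a subsequence.
If the orbits of $\theta_k$ never leave $\mathcal B$, then every limit of translates of $\theta_k$ is zero, so $\sup|\theta_k|\to0$.
Otherwise, translate so that the first contact with $\partial\mathcal B$ occurs at $\rho=0$.
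A subsequence then converges in $C^1_{\rm loc}$ to $\iota Q(e^\rho/\mu)$ with $\mu<\infty$.
The convergence is uniform on $(-\infty,0]$, because translates by amounts tending to $-\infty$ converge to zero.
It is uniform on $[0,\infty)$, because an orbit that is close to an exponentially stable equilibrium
remains close to it under a small forcing.
$\Box$
\vspace{5pt}
\newline
{\bf Proof of Proposition~\ref{Proposition:3.1}.}
Suppose that $\lambda(t_k)\ge R_k:=c\sqrt{T-t_k}$ for some $c\in(0,1)$ and $t_k\to T$.
Lemma~\ref{Lemma:3.1} gives
$$
\sup_{t_k\le t<T}|u(R_k,t)-u(R_k,t_k)|=o\big((T-t_k)R_k^{-2}\big)=o(1).
$$
Fix a large $k$. Then $|u(R_k,t)|\le Q(2)$ for $t_k\le t<T$,
and $|u(r,t_k)|\le\min\{Q(1),Cr\}$ for $r\le R_k$.
For small $\mu$, the comparison principle gives $|u|\le Q(r/\mu)$ in $(0,R_k)\times(t_k,T)$.
Hence $|u|\preceq r$, and $\nabla\Phi$ is bounded up to $T$ by \eqref{eq:2.3}.
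This contradiction proves $\lambda(t)=o(\sqrt\tau)$.

Apply Lemma~\ref{Lemma:3.2} to $\theta(\rho)=u(e^\rho,t)$ with $g=r^2u_t$.
Given $\delta>0$, for small $R$ and $\tau<R^2$ we obtain $|u(r,t)-\iota(t)Q(r/\mu(t))|\le\delta$ on $(0,R)$.
Evaluation at $r=\lambda(t)$ shows that $\mu(t)/\lambda(t)=1+O(\delta)$.
Evaluation at $r=\sqrt\tau$ and the continuity of $u$ show that $\iota(t)$ is constant near $T$.
This proves \eqref{eq:3.2}.
$\Box$

\section{Lower estimate of $u-\pi/2$}
From now on the sign of $u$ is chosen as in Proposition~\ref{Proposition:3.1}. Set
$$
z:=\frac\pi2-u,\qquad\psi:=\frac zU,\qquad S(R):=\sup_{D_R}|\psi|\quad(0<R\le4R_0).
$$
The function $\psi$ satisfies \eqref{eq:2.2}. In this section we prove that it has a finite order of vanishing.
\begin{proposition}
\label{Proposition:4.1}
There exists $\beta>0$ such that $S(R)\succeq R^\beta$ for small $R$.
\end{proposition}
We first reduce to an interval on which $\psi$ has finitely many zeros.
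\begin{lemma}
\label{Lemma:4.1}
There exist $t_0\in(0,T)$ and a finite $r_1\le L$ such that $\psi(\cdot,t_0)$ has finitely many zeros in $(0,r_1)$,
and $\psi(r_1,\cdot)$ either has no zeros or vanishes identically on $[t_0,T]$.
\end{lemma}
{\bf Proof.}
If $L<\infty$, take $r_1=L$. Let $L=\infty$.
By the theorem of Escauriaza, Seregin and \v Sver\'ak~\cite{ESS},
a bounded solution of $|z_t-\Delta z|\le C|z|$ in the exterior of a ball
that vanishes at the final time vanishes identically.
Thus $z(\cdot,T)\equiv0$ would give $z=0$ for all $r>0$ and $t\ge T/2$, contrary to $z(0,t)=\pi/2$.
Hence $z(r_1,T)\neq0$ for some $r_1$, and $z(r_1,t)\ne0$ for $t$ near $T$.

In both cases $z>0$ near $r=0$, locally uniformly in $t<T$.
By Angenent's theorem~\cite{An}, a nontrivial solution of a uniformly parabolic equation on a compact interval,
with smooth coefficients and with each boundary value either nowhere zero or identically zero,
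has finitely many zeros at each positive time. The lemma follows.
$\Box$
\vspace{5pt}
\newline
{\bf Proof of Proposition~\ref{Proposition:4.1}.}
Let $k$ be the number of sign changes of $\psi(\cdot,t_0)$ in $(0,r_1)$.
They divide $(0,r_1)$ into consecutive open intervals $J_0,\dots,J_k$, and $(-1)^i\psi(\cdot,t_0)\ge0$ on $J_i$.
Fix $t_1<T$ close to $T$.
Choose $\delta>0$ so small that $\psi>0$ on $(0,\delta]\times[t_0,t_1]$ and $\delta<\sqrt{T-t_1}/2$.
The constants below do not depend on $t_1$ or on such a small $\delta$.

For $0\le i\le k$, let $\phi_i$ solve \eqref{eq:2.2} in $(\delta,r_1)\times(t_0,t_1]$,
with the same $W$ as for $\psi$ and with initial data $|\psi(\cdot,t_0)|\chi_{J_i}$.
The boundary values are zero, except that $\phi_0=\psi$ at $r=\delta$ and $\phi_k=(-1)^k\psi$ at $r=r_1$.
These data are continuous and nonnegative.
By linearity and the maximum principle,
\begin{equation}
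\label{eq:4.1}
\psi=\sum_{i=0}^k(-1)^i\phi_i,\qquad0\le\phi_i\preceq1.
\end{equation}
For $0\le a\le b\le k$, define
$$
\Theta_{a,b}(x_a,\dots,x_b,t):=\det\big[\phi_i(x_j,t)\big]_{a\le i,j\le b}
$$
on the simplex $\delta\le x_a\le\dots\le x_b\le r_1$. In the interior it satisfies
\begin{equation}
\label{eq:4.2}
\partial_t\Theta_{a,b}=\sum_{j=a}^b\Big(\partial_{x_j}^2+\frac{n-1}{x_j}\partial_{x_j}-W(x_j,t)\Big)\Theta_{a,b}.
\end{equation}

We claim that $\Theta_{a,b}\ge0$, and argue by induction on $b-a$.
The case $a=b$ is contained in \eqref{eq:4.1}.
At $t=t_0$ the supports of the $\phi_i$ are ordered, so $\Theta_{a,b}=\prod_i\phi_i(x_i,t_0)\ge0$.
On the faces $x_j=x_{j+1}$ the determinant vanishes.
On the face $x_a=\delta$ it vanishes if $a>0$, and equals $\phi_0(\delta,t)\Theta_{1,b}\ge0$ if $a=0$.
On the face $x_b=r_1$ it vanishes if $b<k$, and equals $\phi_k(r_1,t)\Theta_{a,k-1}\ge0$ if $b=k$.
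The maximum principle proves the claim.

Put $\Theta:=\Theta_{0,k}$ and $Y:=(1,2,\dots,k+1)$.
Fix $\tau_0>0$ with $\tau_0<T-t_0$ and $(k+2)\sqrt{\tau_0}<r_1$.
At time $t_0$, the function $\Theta$ is bounded below by a positive constant on a fixed cube in $J_0\times\dots\times J_k$.
Comparison with the Dirichlet problem in this cube, followed by the Harnack inequality
in a fixed compact part of the open simplex, gives $\Theta(\sqrt{\tau_0}\,Y,T-\tau_0)\succeq1$.

In the variables $y=x/\sqrt\tau$ and $s=-\log\tau$, equation~\eqref{eq:4.2} has uniformly bounded coefficients
on $\{|y-Y|<1/4\}$, since $0\le W\le2Kr^{-2}$.
By the Harnack inequality, the value of $\Theta$ at $y=Y$ decreases by at most a fixed factor
when $s$ increases by an amount between $1$ and $2$.
Therefore, with $\tau_1:=T-t_1$,
$$
\Theta(\sqrt{\tau_1}\,Y,t_1)\succeq\tau_1^{\beta/2}
$$
for some $\beta>0$.
By \eqref{eq:4.1}, the row $\phi_0$ can be replaced by $\psi$ without changing $\Theta$, and the other rows are bounded.
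Hence
$$
\tau_1^{\beta/2}\preceq\max_{1\le j\le k+1}|\psi(j\sqrt{\tau_1},t_1)|\le S\big((k+2)\sqrt{\tau_1}\big).
$$
Since $t_1$ is arbitrary, the proof is complete.
$\Box$

\section{Asymptotic expansion of $u-\pi/2$}
For $j\ge0$ define
\begin{equation}
\label{eq:5.1}
P_j(r,\tau):=\sum_{i=0}^j\binom ji\frac{(-1)^i}{4^i(n/2)_i}\,r^{2i}\tau^{j-i}.
\end{equation}
This is the solution of $w_t=\Delta_nw$ that is a polynomial in $(r^2,\tau)$ with $P_j(0,\tau)=\tau^j$.
Moreover, $P_j(r,1)$ is a multiple of the Laguerre polynomial $L_j^{(n/2-1)}(r^2/4)$,
so it has exactly $j$ positive zeros, all simple.
\begin{proposition}
\label{Proposition:5.1}
There exist an integer $\ell\ge1$ and a nonvanishing function $b(R)$ such that
$S(R)\preceq|b(R)|R^{2\ell}$ for small $R$ and
\begin{equation}
\label{eq:5.2}
\frac{\psi(Rr,T-R^2\tau)}{b(R)R^{2\ell}}\to P_\ell(r,\tau)
\quad\mbox{in}\quad C^1_{\rm loc}\big((0,\infty)\times[0,\infty)\big)\quad\mbox{as}\quad R\to0.
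\end{equation}
If $(d,\ell)\neq(7,1)$, then $b$ is constant.
If $(d,\ell)=(7,1)$, then $b$ is the function $b_1$ in \eqref{eq:5.5} below,
$b(R)\to0$, and $b(\varrho)/b(R)\to1$ as $R\to0$ uniformly for $R/2\le\varrho\le R$.
\end{proposition}

Put $A(R):=R^{-\gamma}S(R)$. Since $z$ is bounded, so is $A$.
By Proposition~\ref{Proposition:3.1}, $z(r,T)\to0$ as $r\to0$,
and $z(Rr,T-R^2\tau)\to0$ pointwise as $R\to0$.
Hence Proposition~\ref{Proposition:2.1} gives $A(R)\to0$. We have
\begin{equation}
\label{eq:5.3}
\psi_t=\Delta_n\psi-N,\qquad N:=Kr^{\gamma-2}\Big(z-\frac{\sin2z}{2}\Big),\qquad
|N|\preceq r^{-2}|\psi|\min\{1,z^2\}.
\end{equation}
Since $n\ge3$ and $\gamma>1$, it follows that
\begin{align}
\iint_{D_R}|N|\,d\nu\,dt
&\preceq R^{n-1}S(R)\int_0^\infty\min\{1,S(R)^2r^{-2\gamma}\}\,dr\notag\\
\label{eq:5.4}
&\preceq R^nh(R),\qquad h(R):=R^\gamma A(R)^{1+1/\gamma}.
\end{align}
As $S$ is nondecreasing, $h(R)\preceq h(\varrho)$ for $R\le\varrho\le2R$.

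Fix a cut-off function $\eta$ as in \eqref{eq:2.4} for $D_{R_0}$, with $\eta=1$ on $D_{R_0/2}$.
The following lemma is a Taylor formula for $\psi$ with scale-dependent coefficients.
\begin{lemma}
\label{Lemma:5.1}
There exist constants $b_j^0$ such that the functions
\begin{equation}
\label{eq:5.5}
b_j(R):=b_j^0-\frac{(-1)^j}{j!}\iint_{D_{R_0}\setminus D_{2R}}(\partial_t^jG)(\xi,T-s)\,\eta N\,d\nu(\xi)\,ds
\end{equation}
satisfy, for each integer $m\ge0$ and $0<R\le R_0/8$,
\begin{gather}
\label{eq:5.6}
\Big\langle\psi-\sum_{j=0}^mb_j(R)P_j\Big\rangle_R
\preceq R^{2m+2}\Big(1+\int_R^{4R_0}h(\varrho)\varrho^{-2m-3}d\varrho\Big),\\
\label{eq:5.7}
|b_j(\varrho)-b_j(R)|\preceq R^{-2j}h(2R),\qquad R/2\le\varrho\le R.
\end{gather}
\end{lemma}
{\bf Proof.}
Let $w$ be a solution of $w_t=\Delta_nw$ that is smooth in $(r^2,t)$ near $(0,T)$.
The equation expresses all its derivatives at $(0,T)$ through the time derivatives.
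Hence its Taylor polynomial of degree $m$ in $(r^2,\tau)$ is
$\sum_{j\le m}\frac{(-1)^j}{j!}\partial_t^jw(0,T)P_j$.

Apply \eqref{eq:2.4} to $\psi$.
The terms containing derivatives of $\eta$ form such a solution.
It defines $b_j^0$, and its Taylor remainder in $D_R$ is $O(R^{2m+2})$.
Since $E$ has $\nu$-integral $1$, the part of $N$ supported in $D_{2R}$
contributes $O(h(2R))$ to $\langle\,\cdot\,\rangle_R$ by \eqref{eq:5.4}.

Let $(\xi,s)\in D_{2\varrho}\setminus D_\varrho$ with $\varrho\ge2R$.
Then $E(r,\xi,t-s)$ is a smooth solution in $D_R$.
By homogeneity, its Taylor remainder there is $O(R^{2m+2}\varrho^{-n-2m-2})$,
and $(\partial_t^jG)(\xi,T-s)=O(\varrho^{-n-2j})$.
Using \eqref{eq:5.4} and summing over $\varrho=2R,4R,\dots$, we obtain \eqref{eq:5.6}.
The bound on $\partial_t^jG$ and \eqref{eq:5.4} also give \eqref{eq:5.7}.
$\Box$
\vspace{5pt}
\newline
{\bf Proof of Proposition~\ref{Proposition:5.1}.}
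Let $\beta_*:=\sup\{\beta:S(R)=O(R^\beta)\}$.
Then $\beta_*\ge\gamma$, and $\beta_*<\infty$ by Proposition~\ref{Proposition:4.1}.
It suffices to find $\ell$ and $b$ with the stated behavior such that
\begin{equation}
\label{eq:5.8}
\langle\psi-b(R)P_\ell\rangle_R=o\big(|b(R)|R^{2\ell}\big).
\end{equation}
Indeed, Proposition~\ref{Proposition:2.1} then gives the bound on $S$.
Also, \eqref{eq:5.8} gives \eqref{eq:5.2} in $L^1_{\rm loc}$, and interior estimates improve this to $C^1_{\rm loc}$.

Consider first the case $\beta_*>\gamma$.
Take $\beta<\beta_*$ so close to $\beta_*$ that $\beta':=\beta+(\beta-\gamma)/\gamma$ exceeds $\beta_*$,
and such that $\beta'$ is not an even integer.
Then $h(R)\preceq R^{\beta'}$. Let $2m<\beta'<2m+2$.
By \eqref{eq:5.7}, for $j\le m$ we have $b_j(R)=b_j(0)+O(R^{\beta'-2j})$ with some limit $b_j(0)$.
Hence \eqref{eq:5.6} yields
$$
\Big\langle\psi-\sum_{j=0}^mb_j(0)P_j\Big\rangle_R\preceq R^{\beta'}.
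$$
If all $b_j(0)$ vanished, Proposition~\ref{Proposition:2.1} would give $S(R)\preceq R^{\beta'}$,
contrary to $\beta'>\beta_*$.
Let $\ell$ be the first index with $b_\ell(0)\neq0$.
Then \eqref{eq:5.8} holds with $b=b_\ell(0)$, and $2\ell=\beta_*>\gamma$.
In particular, $\ell\ge1$ and $(d,\ell)\neq(7,1)$.

We next show that $\beta_*\ge2$.
Let $R$ be small and $z(R,T)\ne0$. Then $z(R,T)=\iota q(R/\mu)$ with $\mu<R$.
By Lemma~\ref{Lemma:3.1}, Proposition~\ref{Proposition:2.2} applies to $z(\cdot,T)$ with $M\preceq1$.
Since $|z(\mu,T)|\le q(1)/2$, evaluation at $r=\mu$ gives $\mu^\gamma\preceq R^2$.
Thus $|\psi(R,T)|\preceq R^2$ by \eqref{eq:1.3}.
As $|\psi_t|\preceq1$, we get $S(R)\preceq R^2$.

The only remaining case is therefore $d=7$ and $\beta_*=\gamma=2$, where $h(R)=R^2A(R)^{3/2}$.
Put $b:=b_1$ and
$$
\omega(\varrho,R):=\max\Big\{\frac\varrho R,\frac R\varrho\Big\}^{1/2},\qquad
B(R):=\sup_{0<\varrho\le4R_0}\frac{A(\varrho)}{\omega(\varrho,R)}.
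$$
Then
$$
A(\varrho)\le B(\varrho)\le\omega(\varrho,R)B(R),\qquad B(R)\succeq R^{1/2},\qquad \lim_{R\to0}B(R)=0.
$$
By \eqref{eq:5.7}, $b_0(R)=b_0(0)+O(R^2B(R)^{3/2})$ and $b(R)=O(|\log R|)$.
Since $\langle\psi\rangle_R\to0$, \eqref{eq:5.6} with $m=1$ shows that $b_0(0)=0$. Consequently,
\begin{equation}
\label{eq:5.9}
\langle\psi-b(R)P_1\rangle_R\preceq R^2B(R)^{3/2},\qquad
|b(\varrho)-b(R)|\preceq B(R)^{3/2}\quad(R/2\le\varrho\le R).
\end{equation}
It follows that $|b(R)|\preceq B(R)$ and, by Proposition~\ref{Proposition:2.1},
that $A(R/2)\preceq|b(R)|+B(R)^{3/2}$.

Given $\delta>0$, choose $R_\delta$ with $B^{1/2}\le\delta$ on $(0,R_\delta]$.
Summing the second inequality in \eqref{eq:5.9} over the dyadic scales between $\varrho$ and $R$, we obtain
$$
A(\varrho/2)\preceq|b(R)|+\delta\,\omega(\varrho,R)B(R),\qquad\varrho,R\le R_\delta.
$$
The scales $\varrho\ge R_\delta/2$ contribute at most $C_\delta R^{1/2}$ to $B(R)$.
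Thus $B(R)\le C|b(R)|+C\delta B(R)+C_\delta R^{1/2}$, and fixing a small $\delta$ gives
\begin{equation}
\label{eq:5.10}
B(R)\preceq|b(R)|+R^{1/2}.
\end{equation}

If $|b(2^{-i})|\le2^{-i/4}$ for all large $i$, then $A(R)\preceq R^{1/4}$, contrary to $\beta_*=2$.
So $|b(2^{-i})|>2^{-i/4}$ for some arbitrarily large $i$.
For such $i$, \eqref{eq:5.9} and \eqref{eq:5.10} give $b(2^{-i-1})=(1+o(1))b(2^{-i})$,
and hence the same inequality holds for $i+1$.
It therefore holds for all large $i$, and $B(R)\asymp|b(R)|$ for all small $R$.
Now \eqref{eq:5.9} gives \eqref{eq:5.8} with $\ell=1$, as well as the stated behavior of $b$.
$\Box$

\section{Proof of Theorem~\ref{Theorem:1.1}}
We first express the scale $\lambda(t)$ in terms of the coefficient $b$.
\begin{proposition}
\label{Proposition:6.1}
We have $b(R)>0$ for small $R$, and
\begin{equation}
\label{eq:6.1}
a_0\lambda(t)^\gamma\sim b(\sqrt\tau)\,\tau^\ell\quad\mbox{as}\quad t\to T.
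\end{equation}
Furthermore, for small $\delta>0$ and $t$ close to $T$, $z(\cdot,t)>0$ on $(0,\delta\sqrt\tau]$.
\end{proposition}
{\bf Proof.}
Put $R:=\sqrt\tau$, $b:=b(R)$ and $\iota:=\mbox{sgn}\,b$.
By Proposition~\ref{Proposition:5.1} and \eqref{eq:2.3}, $|\psi_t|\preceq|b|R^{2\ell}r^{-2}$ in $D_{4R}$.
As $n>2$, Proposition~\ref{Proposition:2.1} applied to $\psi_t$ improves this to
\begin{equation}
\label{eq:6.2}
|z_t|\preceq|b|R^{2\ell-2}U\quad\mbox{in}\quad D_{2R}.
\end{equation}
Fix a small $\delta>0$. By \eqref{eq:5.2},
$$
z(\delta R,t)=bR^{2\ell}(\delta R)^{-\gamma}\big(1+O(\delta^2)+o(1)\big),
$$
and this tends to $0$ as $t\to T$.
Define $\mu$ by $z(\delta R,t)=\iota q(\delta R/\mu)$. Then $\delta R/\mu\to\infty$, and \eqref{eq:1.3} gives
\begin{equation}
\label{eq:6.3}
a_0\mu^\gamma=|b|R^{2\ell}\big(1+O(\delta^2)+o(1)\big).
\end{equation}
By \eqref{eq:6.2}, \eqref{eq:6.3} and Proposition~\ref{Proposition:2.2},
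\begin{equation}
\label{eq:6.4}
|z(r,t)-\iota q(r/\mu)|\le C\delta^2(\mu/r)^\gamma,\qquad0<r\le\delta R,
\end{equation}
where $C$ is independent of $\delta$.
Taking $r=\mu$ and using \eqref{eq:3.2}, we find
$$
\iota q(1)=q(\mu/\lambda(t))+O(\delta^2)+o(1).
$$
Since $q>0$ and $q'<0$, this implies $\iota=1$ and $\mu/\lambda(t)=1+O(\delta^2)+o(1)$.
As $\delta$ is arbitrary, \eqref{eq:6.1} follows from \eqref{eq:6.3}.
Finally, $z>0$ on $(0,\mu]$ by \eqref{eq:3.2},
and on $[\mu,\delta R]$ by \eqref{eq:6.4} and $q(y)\asymp y^{-\gamma}$ for $y\ge1$.
$\Box$
\vspace{5pt}
\newline
{\bf Proof of Theorem~\ref{Theorem:1.1}.}
Assertion \eqref{eq:1.5} follows from \eqref{eq:3.2}, from $z(r,T)\to0$ as $r\to0$,
and from the boundedness of $u_t$ away from the origin.
Taking $(r,\tau)=(1,0)$ in \eqref{eq:5.2}, we have
\begin{equation}
\label{eq:6.5}
z(R,T)\sim\frac{(-1)^\ell\,b(R)}{4^\ell(n/2)_\ell}\,R^{2\ell-\gamma}\quad\mbox{as}\quad R\to0.
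\end{equation}
If $(d,\ell)\ne(7,1)$, then $b$ is constant, and \eqref{eq:6.1} and \eqref{eq:6.5} give (I) with $c=(b/a_0)^{1/\gamma}$.
\vspace{3pt}

We turn to (II). Let $d=7$ and $\ell=1$, and write $b=b(R)$. By \eqref{eq:5.5},
$$
b(R/2)-b(R)=\iint_{D_{2R}\setminus D_R}(\partial_tG)(r,\tau)\,(6z-3\sin2z)\,r^2dr\,dt.
$$
In this region $|\partial_tG|\preceq R^{-5}$ and $|z|\preceq\min\{1,bR^2r^{-2}\}$.
The part with $r\ge R$ is therefore $O(b^3)$.

The remaining part is $\{r<R,\ R^2\le\tau<4R^2\}$.
There $\lambda(t)^2=(1+o(1))b\tau/a_0$ uniformly, by \eqref{eq:6.1}.
Substitute $r=\lambda(t)y$.
Then $z\to q(y)$ by \eqref{eq:3.2}, and $|6z-3\sin2z|\preceq\min\{1,y^{-6}\}$.
For each fixed $y$, we also have
$$
(\partial_tG)(\lambda(t)y,\tau)\sim(\partial_tG)(0,\tau)=-\frac{3}{4\sqrt\pi}\,\tau^{-5/2}.
$$
By dominated convergence,
$$
b(R/2)-b(R)\sim-\frac{3I_0}{4\sqrt\pi}\Big(\frac b{a_0}\Big)^{3/2}\int_{R^2}^{4R^2}\frac{d\tau}{\tau}.
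$$
By \eqref{eq:1.4}, this means that $b(R/2)^{-1/2}-b(R)^{-1/2}\to\kappa a_0^{-1/2}\log4$.
Summing over dyadic scales, we conclude that
$$
b(R)\sim\frac{a_0}{\kappa^2(\log R^2)^2}\quad\mbox{as}\quad R\to0.
$$
Together with \eqref{eq:6.1} and \eqref{eq:6.5}, this proves (II).
\vspace{3pt}

For (III), take $\delta$ small and $M$ large, so that the $\ell$ positive zeros of $P_\ell(\cdot,1)$ lie in $(\delta,M)$.
By Proposition~\ref{Proposition:6.1}, $z$ has no zeros in $(0,\delta\sqrt\tau]$.
By \eqref{eq:5.2} with $R=\sqrt\tau$, it has exactly $\ell$ zeros in $[\delta\sqrt\tau,M\sqrt\tau]$, all simple.
Since $P_\ell(1,\cdot)\neq0$ on $[0,M^{-2}]$, \eqref{eq:5.2} with $R=r$
shows that it has no zeros in $[M\sqrt\tau,r_0]$ if $r_0$ is small.
\vspace{3pt}

It remains to prove \eqref{eq:1.6}.
Fix $t_2$ close to $T$ and put $\lambda_*(t):=\inf_{t_2\le s\le t}\lambda(s)$.
By (I) and (II), $\lambda_*(t)\sim\lambda(t)$.
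Let $t$ be close to $T$.
We have $|u(r,t_2)|\le Cr\le Q(r/\lambda_*(t))$ for $r\le\lambda_*(t)$,
and $|u(\lambda_*(t),s)|\le Q(1)$ for $t_2\le s\le t$ by \eqref{eq:3.1}.
The comparison principle gives $|u(r,t)|\le Q(r/\lambda_*(t))$ for $r\le\lambda_*(t)$.
Hence $|u(r,t)|\preceq r/\lambda(t)$ for all $r$, and \eqref{eq:2.1} and \eqref{eq:2.3} yield
\begin{equation}
\label{eq:6.6}
|\nabla\Phi(x,t)|\preceq1+\frac{1}{\lambda(t)+|x|}.
\end{equation}
Thus the solutions $\Phi(\lambda(t)y,t+\lambda(t)^2s)$, $-1\le s\le0$, have uniformly bounded gradients.
By parabolic regularity and \eqref{eq:3.2}, their values at $s=0$ converge to $\Phi_Q$ in $C^1_{\rm loc}({\bf R}^d)$.
Combining this with \eqref{eq:6.6}, we obtain \eqref{eq:1.6}. The theorem is proved.
$\Box$

\section{Proof of Theorem~\ref{Theorem:1.2}}
Let $u^\sigma$ be the solution with initial data $u_0+\sigma\zeta$ and let $T_\sigma$ be its maximal existence time.
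By the symmetry $u\mapsto-u$, it suffices to consider those $\sigma\in\Sigma_j$
for which Theorem~\ref{Theorem:1.1} holds without changing the sign.
By Proposition~\ref{Proposition:5.1}, each such $\sigma$ belongs, for some integer $k>2/L$,
to the set $\Sigma^k$ of parameters with $4k^{-2}\le T_\sigma\le k$ and
\begin{equation}
\label{eq:7.1}
\Big|u^\sigma(r,t)-\frac\pi2\Big|\le k\,(r^2+T_\sigma-t)^j\,U(r),\qquad r<k^{-1},\quad0<T_\sigma-t<k^{-2}.
\end{equation}
Fix $k$ and $\alpha\in(0,\gamma)$.

The function $y^{-\gamma}$ is an eigenfunction of $H+\frac y2\partial_y$ with eigenvalue $-\gamma/2$,
and it has finite energy with respect to $e^{-y^2/4}y^{d-1}dy$.
Using its truncations as test functions, we find $\epsilon\in(0,1)$ such that the first Dirichlet eigenvalue of
$$
-\Delta+\frac y2\partial_y-\frac{K-\epsilon}{y^2}\quad\mbox{on}\quad(\epsilon,\epsilon^{-1})
$$
is less than $-\alpha/2$. Let $\varphi>0$ be a corresponding eigenfunction.

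Let $\sigma<\sigma'$ belong to $\Sigma^k$, and put $\tau:=\min\{T_\sigma,T_{\sigma'}\}-t$.
The difference $v:=u^{\sigma'}-u^\sigma$ is nonnegative and solves $v_t=\Delta v+Vv$.
Here $V=Kr^{-2}\cos2\xi$, with $\xi$ between $\pi/2-u^\sigma$ and $\pi/2-u^{\sigma'}$.
Since $2j>\gamma$, \eqref{eq:7.1} provides a small $\tau_0>0$, depending only on $d$, $j$, $k$ and $\epsilon$,
with the following property.
If $0<\tau_1\le\tau_0$ and $|T_\sigma-T_{\sigma'}|\le\tau_1$, then
\begin{equation}
\label{eq:7.2}
V\ge\frac{K-\epsilon}{r^2},\qquad v\preceq\tau^{j-\gamma/2}
\qquad\mbox{for}\quad\epsilon\le\frac r{\sqrt\tau}\le\epsilon^{-1},\quad\tau_1\le\tau\le\tau_0.
\end{equation}
In this region $\tau^{-\alpha/2}\varphi(r/\sqrt\tau)$ is a subsolution of the equation for $v$,
and it vanishes on the lateral boundary.

We have $v(\cdot,0)=(\sigma'-\sigma)\zeta$ and $|V|\le Kr^{-2}$.
Comparison near a point where $\zeta>0$, followed by the Harnack inequality on a compact subinterval of $(0,L)$,
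gives $v\succeq\sigma'-\sigma$ on the slice $\tau=\tau_0$ of the region.
The constant is uniform for $\sigma,\sigma'\in\Sigma^k$.
By the comparison principle and \eqref{eq:7.2}, at $\tau=\tau_1$ and $r=\sqrt{\tau_1}$ we get
$$
(\sigma'-\sigma)\,\tau_1^{-\alpha/2}\preceq v\preceq\tau_1^{j-\gamma/2}.
$$
Letting $\tau_1$ decrease to $|T_\sigma-T_{\sigma'}|$, we conclude that
$$
|\sigma-\sigma'|\preceq|T_\sigma-T_{\sigma'}|^{\,j-(\gamma-\alpha)/2}
\qquad\mbox{whenever}\quad|T_\sigma-T_{\sigma'}|\le\tau_0.
$$
Divide $[0,k]$ into $O(\delta^{-1})$ intervals of length $\delta\le\tau_0$.
Then $\Sigma^k$ is covered by $O(\delta^{-1})$ sets of diameter $O(\delta^{j-(\gamma-\alpha)/2})$,
so its Hausdorff dimension is at most $(j-(\gamma-\alpha)/2)^{-1}$.
Letting $\alpha\to\gamma$ and taking the union over $k$ completes the proof.
$\Box$

\begin{thebibliography}{99}
\bibitem{An} S. Angenent, The zero set of a solution of a parabolic equation,
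J. Reine Angew. Math. {\bf 390} (1988), 79--96.
\bibitem{B} P. Biernat, Non-self-similar blow-up in the heat flow for harmonic maps in higher dimensions,
Nonlinearity {\bf 28} (2015), 167--185.
\bibitem{BS1} P. Biernat and Y. Seki, Type II blow-up mechanism for supercritical harmonic map heat flow,
Int. Math. Res. Not. (2019), 407--456.
\bibitem{BS2} P. Biernat and Y. Seki, Transition of blow-up mechanisms in $k$-equivariant harmonic map heat flow,
Nonlinearity {\bf 33} (2020), 2756--2796.
\bibitem{BW} P. Bizo\'n and A. Wasserman, Nonexistence of shrinkers for the harmonic map flow in higher dimensions,
Int. Math. Res. Not. (2015), 7757--7762.
\bibitem{CD} Y. Chen and W.-Y. Ding, Blow-up and global existence for heat flows of harmonic maps,
Invent. Math. {\bf 99} (1990), 567--578.
\bibitem{CG} J.-M. Coron and J.-M. Ghidaglia, Explosion en temps fini pour le flot des applications harmoniques,
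C. R. Acad. Sci. Paris S\'er. I Math. {\bf 308} (1989), 339--344.
\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak, Backward uniqueness for parabolic equations,
Arch. Ration. Mech. Anal. {\bf 169} (2003), 147--157.
\bibitem{F} H. Fan, Existence of the self-similar solutions in the heat flow of harmonic maps,
Sci. China Ser. A {\bf 42} (1999), 113--132.
\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, Generic regularity of free boundaries for the obstacle problem,
Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 132} (2020), 181--292.
\bibitem{GIN} T.-E. Ghoul, S. Ibrahim and V. T. Nguyen,
On the stability of type II blowup for the 1-corotational energy-supercritical harmonic heat flow,
Anal. PDE {\bf 12} (2019), 113--187.
\bibitem{IIY} N. Ioku, K. Ishige and E. Yanagida,
Sharp decay estimates in Lorentz spaces for nonnegative Schr\"odinger heat semigroups,
J. Math. Pures Appl. {\bf 103} (2015), 900--923.
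\bibitem{JK} W. J\"ager and H. Kaul,
Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems,
J. Reine Angew. Math. {\bf 343} (1983), 146--161.
\bibitem{JeK} U. Jeong and T. Kim,
Classification for the 2-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension 6,
arXiv:2609.27683.
\bibitem{KMc} S. Karlin and J. McGregor, Coincidence probabilities,
Pacific J. Math. {\bf 9} (1959), 1141--1164.
\bibitem{KM} K. Kim and F. Merle,
On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation,
arXiv:2404.04247.
\bibitem{Ki} T. Kim,
No bubble trees for the 1-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions,
arXiv:2608.22447.
\bibitem{Ma} H. Matano, Blow-up in nonlinear heat equations with supercritical power nonlinearity,
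Contemp. Math. {\bf 446} (2007), 385--412.
\bibitem{MZ} F. Merle and H. Zaag, Optimal estimates for blowup rate and behavior for nonlinear heat equations,
Comm. Pure Appl. Math. {\bf 51} (1998), 139--196.
\bibitem{Mi1} N. Mizoguchi, Rate of type II blowup for a semilinear heat equation,
Math. Ann. {\bf 339} (2007), 839--877.
\bibitem{Mi2} N. Mizoguchi, Blow-up rate of type II and the braid group theory,
Trans. Amer. Math. Soc. {\bf 363} (2011), 1419--1443.
\end{thebibliography}

\end{document}
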